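# Fano manifolds without toric degenerations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge7$ we construct a deformation family of smooth Fano varieties none of whose members has a $\mathbb Q$-Gorenstein degeneration to a toric Fano variety. The obstruction comes from a saturation theorem for the valuation attached to such a degeneration. A companion construction shows that the quantum period does not determine the deformation family of a smooth Fano variety.

## 1. Introduction

We work over $\mathbb C$. A *Fano manifold* is a smooth projective variety with $-K$ ample. A *deformation family* is a connected component of the moduli stack of Fano manifolds.

**Definition.** A *toric degeneration* is a flat projective morphism $\mathcal X\to C$ to a smooth pointed curve $(C,0)$ such that the general fibre $X$ is a Fano $n$-fold, the scheme-theoretic fibre $X_0$ is a normal toric variety, and
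$$\operatorname{vol}(-K_{X_0})=(-K_X)^n. \tag{1}$$

Every $\mathbb Q$-Gorenstein degeneration to a toric Fano variety satisfies (1), because $K_{\mathcal X}$ is then $\mathbb Q$-Cartier. These are the degenerations used in mirror symmetry.

### The problem and previous results

The mirror-symmetric approach to Fano classification [CCGGK, CKPT] finds Fano manifolds by smoothing toric varieties. Can it find all of them? Przyjalkowski conjectured that every Fano manifold has a toric Landau–Ginzburg model, and a degeneration to a toric Fano variety is part of such a model ([Pr, Conjecture 38], [KP, §5]).

Degenerations to toric varieties are known for:

- del Pezzo surfaces (see [CKPT]);
- Fano threefolds of Picard rank one, and Fano complete intersections in projective space [ILP];
- Fano threefolds with $-K$ very ample [KKPS];
- flag varieties and spherical varieties [Cal, AB].

On the negative side, Batyrev [Ba] showed that *small* toric degenerations need not exist. Also, some *singular* Fano varieties have $H^0(-K)=0$, which rules out a toric degeneration. It is asked in [B+, §8] whether this vanishing is the only obstruction. To my knowledge, no deformation family of smooth Fano varieties was known to have no toric degeneration.

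### Results

Let
$$F=\{(U,[x],[y]) :\ U\in \operatorname{Gr}(2,5),\ \ [x],[y]\in\mathbb P(\mathfrak{sl}(U)),\ \ xy+yx=0\}.$$

**Theorem A.** *The variety $F$ is a rigid Fano ninefold, and no member of its deformation family has a toric degeneration. Moreover, for every $n\ge7$ there is a Fano $n$-fold with $-K$ very ample such that no member of its deformation family has a toric degeneration.*

This answers the question in [B+] negatively. It disproves Przyjalkowski's conjecture when the degeneration is required to be $\mathbb Q$-Gorenstein, as in [KP, §4] and [CKPT], or merely to preserve the anticanonical degree. I do not exclude flat limits that are non-normal or violate (1), and I do not settle dimensions $4,5,6$.

The same programme expects that a Fano manifold is determined, up to deformation, by its quantum period ([CKPT, §1], [KP, §3], [CKV]). This is known in dimension at most three [CCGK]. Replacing $-1$ by a cube root of unity in the definition of $F$ leads to a counterexample.

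**Theorem B.** *For $j\ge1$ and $n\ge28j$ there are $j+1$ rigid Fano $n$-folds that lie in distinct deformation families and have the same quantum period.*

### Method and credit

The starting point is Castronovo's construction of Lagrangian tori in Grassmannians [Ca], which builds on [RW, HK]. There, a torus chart gives a valuation and a toric degeneration. The anticanonical Okounkov body is polar to the Newton polytope of a potential, so the origin is an interior point, and the distinguished Lagrangian torus lies over it.

We run this construction backwards. Any toric degeneration gives a valuation whose anticanonical values surround the origin (§2). This forces the value semigroup to be saturated for *all* line bundles (§3). Saturation is incompatible with the anticommuting matrices carried by $F$ (§5).

The proof of saturation uses the Kawamata–Shokurov technique of lifting a section from an isolated non-klt centre. It is related in spirit to [dFH] and [LXZ]. The examples in Theorem A were suggested by the known obstruction to *equivariant* toric degenerations in complexity one [IS]. Theorem B uses Okubo's algebra [Ok]. Comparing a rigid variety with its complex conjugate is an idea familiar from surfaces of general type [KK].

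## 2. The valuation of a toric degeneration

Fix a toric degeneration $\mathcal X\to C$. After shrinking, $C$ is affine, the fibres other than $X_0$ are Fano manifolds, and the point $0$ is cut out by a function $t$. The variety $\mathcal X$ is normal, and it is smooth over $C$ along the smooth locus of $X_0$. Let $X_\eta$ be the generic fibre, defined over $k=\mathbb C(C)$, and put $\mathbb K=\mathbb C(\mathcal X)$.

Choose $w_1,\dots,w_n\in\mathbb K$ that restrict to standard coordinates on the dense torus of $X_0$. Let $\nu_0$ be the valuation of $\mathbb C(X_0)$ that sends a Laurent polynomial to its lexicographically lowest exponent. Define
$$\nu(f)=\bigl(r,\ \nu_0((t^{-r}f)|_{X_0})\bigr),\qquad r=\operatorname{ord}_{X_0}f .$$
This is a valuation $\mathbb K^*\to\mathbb Z^{n+1}$ for the lexicographic order. Its residue field is $\mathbb C$, and $\nu(t),\nu(w_1),\dots,\nu(w_n)$ is the standard basis.

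Put
$$\Omega=\frac{dt}{t}\wedge\frac{dw_1}{w_1}\wedge\dots\wedge\frac{dw_n}{w_n},$$
and let $K_\eta$ be the restriction of $\operatorname{div}\Omega$ to $X_\eta$. It is a canonical divisor. For a divisor $L$ on $X_\eta$, we regard nonzero sections of $L$ as functions $f\in\mathbb K^*$ with $\operatorname{div}f+L\ge0$ on $X_\eta$.

**Lemma 2.1.** *There is $m>0$ such that for each $u\in\{0,\pm e_1,\dots,\pm e_n\}\subset\mathbb Z^n$ some $g_u\in H^0(X_\eta,-mK_\eta)$ has $\nu(g_u)=(0,u)$.*

*Proof.* Let
$$\Delta=\{u\in\mathbb R^n:\langle u,v\rangle\ge-1\text{ for every primitive ray generator }v\text{ of the fan of }X_0\}.$$
The origin is an interior point of $\Delta$, and $\operatorname{vol}(-K_{X_0})=n!\operatorname{vol}\Delta$.

The divisor $K_{\mathcal X}=\operatorname{div}(t\Omega)$ does not contain $X_0$. On the smooth locus of $X_0$ it restricts to minus the toric boundary. The $\mathcal O(C)$-module $V_i=H^0(\mathcal X,-iK_{\mathcal X})$ is finitely generated and torsion-free, of rank $h^0(X_\eta,-iK_\eta)$. An element of $V_i$ that vanishes along $X_0$ lies in $tV_i$. Hence restriction embeds $V_i/tV_i$ in the space of Laurent polynomials supported in $i\Delta$.

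Let $\Gamma_i\subset i\Delta\cap\mathbb Z^n$ be the set of lowest exponents of nonzero elements of the image. Then $|\Gamma_i|=h^0(X_\eta,-iK_\eta)$. By (1), the set $\Gamma_i$ omits only $o(i^n)$ lattice points of $i\Delta$.

Fix $u$. Since $0$ is interior to $\Delta$, the number of lattice points $u'$ with $u',u-u'\in i\Delta$ grows like a positive multiple of $i^n$. So $u\in\Gamma_i+\Gamma_i$ for all large $i$. Multiplying two sections proves the lemma with $m=2i$. ∎

## 3. Saturation

We use relative Kawamata–Viehweg vanishing [KMM, Theorem 1-2-3] in the following form. Let $Y$ be smooth and projective over the affine curve $C$. Let $Q$ be a $\mathbb Q$-divisor with simple normal crossing support that is nef and big over $C$. Then $H^1(Y,K_Y+\lceil Q\rceil)=0$.

**Theorem 3.1.** *Let $L$ be any divisor on $X_\eta$, let $d\ge1$, and let $0\ne f\in H^0(X_\eta,dL)$. If $\nu(f)\in d\,\mathbb Z^{n+1}$, then there is a nonzero $s\in H^0(X_\eta,L)$ with $\nu(s)=\nu(f)/d$.*

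*Proof.* Choose $g\in\mathbb K^*$ with $\nu(g)=\nu(f)/d$. Replacing $f$ by $f/g^d$ and $L$ by $L+\operatorname{div}g$, we may assume $\nu(f)=0$.

*Step 1: monomial coordinates.* Embed $X_\eta$ by a multiple of $-K_\eta$ and take the normalization of its closure over $C$. This model carries a relatively ample $\mathbb Q$-Cartier divisor whose restriction to $X_\eta$ is $-K_\eta$. Choose a projective resolution $Y$ of the model, and let $P$ be the pullback of that divisor. Thus $P$ is nef and big over $C$. We choose $Y$ so that $P$ and the divisors of $t,w_i,f,g_u$ are all supported on one simple normal crossing divisor.

The valuation $\nu$ has a centre $o$ on $Y$ lying over $0$. It is a closed point, because the residue field of $\nu$ is $\mathbb C$. Choose local coordinates $z_0,\dots,z_n$ at $o$ such that the normal crossing divisor is locally contained in $\{z_0\cdots z_n=0\}$. Each of $t,w_i,f,g_u$ is then a unit times a Laurent monomial in the $z_j$.

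The values of $t,w_1,\dots,w_n$ form a basis of $\mathbb Z^{n+1}$. Therefore their exponent matrix is unimodular, and $\nu(z_0),\dots,\nu(z_n)$ is also a basis. This has two consequences.

- The exponent of a monomial is determined by its value. In particular $f$ is a unit at $o$.
- The form $\Omega$ is a unit times $\bigwedge_j dz_j/z_j$. Indeed, the ratio is regular at $o$, and its value there is the determinant of the exponent matrix.

*Step 2: sections isolating $o$.* By Lemma 2.1, every vector in $\mathbb Z^{n+1}$ is the value of an integer power of $t$ times a product of the $g_u$. Such a product can be lengthened by factors $g_0$ without changing its value, and $t$ is a unit on $X_\eta$. So for some $\ell\ge2$ there are products of this kind
$$G_0,\dots,G_n\in H^0(X_\eta,-\ell K_\eta)$$
such that, near $o$,
$$G_j=(\text{unit})\cdot\frac{z_j^{\,n+2}}{z_0\cdots z_n}.$$

Blow up $o$. Let $E\cong\mathbb P^n$ be the exceptional divisor and $Z_j$ the strict transform of $\{z_j=0\}$. The fractional ideal $(G_0,\dots,G_n)$ is now invertible near $E$. Further blow-ups away from $E$ give a smooth model $Y'$ on which this ideal equals $\mathcal O(-R)$ for a divisor $R$, and on which $R$, $P$ and $\operatorname{div}f$ together have simple normal crossing support. We keep the letter $P$ for its pullback.

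The divisor $-R$ is nef over $C$, since the $G_j$ generate $\mathcal O(-R)$. Set $K_{Y'}=\operatorname{div}\Omega$. Near $E$ we have
$$R=E-\sum_j Z_j,\qquad K_{Y'}=-E-\sum_j Z_j,\qquad \operatorname{div}f=0. \tag{2}$$

*Step 3: vanishing.* For small rational $\varepsilon>0$, put $c=(1-\varepsilon)/\ell$ and
$$Q=\varepsilon P-cR-\tfrac1d\operatorname{div}f .$$
This divisor is nef and big over $C$. Near $E$ it is supported on $E\cup\bigcup Z_j$. As $\varepsilon\to0$, its coefficient along each $Z_j$ tends to $1/\ell$, and its coefficient along $E$ tends to $-1/\ell$. So for small $\varepsilon$ we have $\lceil Q\rceil=\sum Z_j$ near $E$. By (2), the divisor
$$D=K_{Y'}+\lceil Q\rceil+E$$
is zero in a neighbourhood of $E$.

Vanishing gives $H^1(Y',D-E)=0$. Hence $1\in H^0(E,\mathcal O_E)$ lifts to a section $s\in H^0(Y',D)$. The function $s$ is regular and nonvanishing near $E$. It is therefore a unit at $o$, and $\nu(s)=0$.

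*Step 4: the generic fibre.* Along the prime divisors of $X_\eta$ we have
$$P=-K_\eta,\qquad R\ge\ell K_\eta,\qquad -\tfrac1d\operatorname{div}f\le L.$$
Since $\varepsilon+c\ell=1$, this gives $Q\le L-K_\eta$ there. The right side is integral, and $E$ lies over $0$. Thus $D\le L$ on $X_\eta$, and $s\in H^0(X_\eta,L)$. ∎

**Corollary 3.2.** *Let $a\in H^0(X_\eta,2L_1)$ and $b\in H^0(X_\eta,2L_2)$ be nonzero. Suppose that*
$$a\alpha^2+b\beta^2=\gamma^2$$
*has a solution $(\alpha,\beta,\gamma)\ne0$ in $\mathbb K^3$. Then one of $L_1$, $L_2$, $L_1+L_2$ has a nonzero section on $X_\eta$.*

*Proof.* Two nonzero terms of the equation must have the same value. So one of $\nu(a)$, $\nu(b)$, $\nu(ab)$ lies in $2\mathbb Z^{n+1}$. Apply Theorem 3.1 with $d=2$. ∎

## 4. Two standard tools

### Moduli

A Fano manifold has $H^2(T_X)=0$ by Akizuki–Nakano vanishing. So the moduli stack is smooth, and each deformation family $\mathfrak M$ is irreducible. A *rigid* Fano manifold, meaning one with $H^1(T_X)=0$, is an open point of $\mathfrak M$. In particular, non-isomorphic rigid Fano manifolds lie in different families.

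**Lemma 4.1.** *Let $(X_s)_{s\in S}$ be a family of members of $\mathfrak M$ over a smooth variety $S$, with surjective Kodaira–Spencer maps. Suppose there is a toric degeneration with general fibre in $\mathfrak M$. Then there is one whose generic fibre is $X_s$ for a point $s\in S(k)$.*

*Proof.* The morphism $S\to\mathfrak M$ is smooth, so its image is open and dense.

Embed the given degeneration in $\mathbb P^N\times C$ by a high power of a relatively ample bundle. Let $\mathcal H$ be the open part of the Hilbert scheme parametrizing members $X$ of $\mathfrak M$ with $H^1(\mathcal O_X(1))=0$. Since $H^2(\mathcal O_X)=0$, the Euler sequence gives $H^1(T_{\mathbb P^N}|_X)=0$. Hence $\mathcal H\to\mathfrak M$ is smooth, and so open. The preimage $\mathcal H'$ of the image of $S$ is therefore open and dense in $\mathcal H$.

It follows that $[X_0]$ lies in the closure of $\mathcal H'$. Take an irreducible curve through $[X_0]$ that meets $\mathcal H'$. Pass to a smooth finite cover whose generic point lifts to $S$, and pull back the universal family. Condition (1) still holds, because $(-K)^n$ is constant on $\mathfrak M$. ∎

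### Bundles on Grassmannians

Let $U$ be the tautological bundle on $B=\operatorname{Gr}(q,N)$, and let $H$ be the Plücker class. Call a vector bundle on $B$ *associated* if it is obtained from $U$ by a representation of $GL_q$. Such a bundle is a sum of Schur bundles $S_\lambda U^*$, with integers $\lambda_1\ge\dots\ge\lambda_q$.

**Lemma 4.2.**

1. *An associated bundle has cohomology only in degrees divisible by $N-q$.*
2. *A nontrivial irreducible representation of $PGL_q$ gives a bundle with no nonzero sections.*
3. *Let $GL_q$ act on a rational homogeneous variety $\Phi$, not necessarily transitively, and let $M\to B$ be the associated $\Phi$-bundle. If $N-q\ge2$, then $H^1(M,T_M)=0$.*

*Proof.* By Bott's theorem [Bo], $S_\lambda U^*$ has no cohomology if the sequence $(\lambda,0^{N-q})+(N,\dots,1)$ has a repeated entry. Otherwise it has cohomology only in the degree equal to the number of inversions. The last $N-q$ entries are consecutive integers, so each of the first $q$ entries contributes either $0$ or $N-q$ inversions. This proves (1). Sections exist only if $\lambda_q\ge0$. In (2) we have $\sum\lambda_i=0$ and $\lambda\ne0$, so $\lambda_q<0$.

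For (3), the bundles $\mathcal O_\Phi$ and $T_\Phi$ have no higher cohomology, and $H^1(B,T_B)=0$ [Bo]. So the pullback of $T_B$ has no $H^1$. The direct image of $T_{M/B}$ is an associated bundle, so $H^1(T_{M/B})=0$ by (1). ∎

Throughout, $\mathbb P(\cdot)$ denotes the space of lines.

## 5. Proof of Theorem A

### The ninefold

Let $B=\operatorname{Gr}(2,5)$ and $\mathcal V=\mathfrak{sl}(U)$. Let $h_1,h_2$ be the classes of $\mathcal O(1)$ on the two factors of $\mathbb P(\mathcal V)\times_B\mathbb P(\mathcal V)$. Traceless $2\times2$ matrices satisfy
$$xy+yx=\operatorname{tr}(xy)\,I,\qquad x^2=-\det(x)\,I .$$
So $F$ is the divisor $\operatorname{tr}(xy)=0$, of class $h_1+h_2$. It is a bundle over $B$ whose fibre is the flag threefold in $\mathbb P^2\times\mathbb P^2$. Thus $F$ is smooth of dimension $9$, and $H^1(T_F)=0$ by Lemma 4.2(3).

Since $\mathcal V^*(H)\cong\operatorname{Sym}^2U^*$, the classes $A_i=h_i+H$ are globally generated, and $A_1+A_2+H$ is very ample. Since $\det\mathcal V$ is trivial, adjunction gives
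$$-K_F=2h_1+2h_2+5H=2A_1+2A_2+H .$$
Hence $F$ is a rigid Fano manifold.

### The examples in dimension $n\ge7$

Put $M=F\times\mathbb P^{n-7}$ and $\mathcal E=\mathcal O(A_1)\oplus\mathcal O(A_2)$. By the Künneth formula, $H^1(T_M)=0$.

The expressions $\det x$ and $\det y$ are nonzero sections of $2h_1$ and $2h_2$. Let $S\subset H^0(M,\mathcal E)$ be the set of sections $s$ whose zero scheme $X_s$ is smooth of codimension two and is not contained in $\{\det x\det y=0\}$. This set is open, and it is nonempty by Bertini's theorem. The class $-K_M-A_1-A_2$ is very ample, so $-K_{X_s}$ is very ample.

We use the Koszul resolution
$$0\to\mathcal O(-A_1-A_2)\to\mathcal O(-A_1)\oplus\mathcal O(-A_2)\to\mathcal O_M\to\mathcal O_{X_s}\to0. \tag{3}$$

**Lemma 5.1.** *Each $X_s$ is connected. None of $h_1$, $h_2$, $h_1+h_2$ has a nonzero section on $F$ or on $X_s$. This remains true for points $s$ of $S$ over any extension field of $\mathbb C$.*

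*Proof.* The direct image of $\mathcal O(h_i)$ on $B$ is $\mathcal V^*$. That of $\mathcal O(h_1+h_2)$ is $(\mathcal V^*\otimes\mathcal V^*)/\mathcal O$. These bundles involve only the irreducible representations of $PGL_2$ of dimensions $3$ and $5$. By Lemma 4.2(2), the three classes have no sections on $F$ or on $M$.

Let $L\in\{0,h_1,h_2,h_1+h_2\}$. On the flag threefold, the bundles $L-A_i$ and $L-A_1-A_2$ have bidegree $(p,p')$ with $p,p'\ge-1$. Such bundles have no higher cohomology. So their cohomology on $M$ equals that of associated bundles on $B$, which lies in degrees $0,3,6$. In particular
$$H^1(M,L-A_i)=H^2(M,L-A_1-A_2)=0.$$
By (3), the map $H^0(M,L)\to H^0(X_s,L)$ is surjective. This proves both assertions. The vanishings used are preserved by field extension. ∎

**Lemma 5.2.** *The Kodaira–Spencer maps of $(X_s)_{s\in S}$ are surjective.*

*Proof.* The Kodaira–Spencer map is the composite
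$$H^0(M,\mathcal E)\to H^0(X_s,\mathcal E|_{X_s})\to H^1(T_{X_s}).$$
The classes $A_i-A_j$ and $-A_i$ have the form $K_M+\text{ample}$. Kodaira vanishing and (3) show that the first arrow is surjective.

For the second arrow it suffices to show $H^1(T_M|_{X_s})=0$. By (3), this follows from
$$H^1(T_M)=H^2(T_M(-A_i))=H^3(T_M(-A_1-A_2))=0 .$$
We have seen the first vanishing. The others follow from Akizuki–Nakano vanishing, since
$$T_M(-A)\cong\Omega_M^{\dim M-1}(-K_M-A)$$
and $-K_M-A$ is ample for $A=A_1,\ A_2,\ A_1+A_2$. ∎

### The contradiction

Suppose the deformation family of $F$, or that of the $X_s$, has a toric degeneration. By Lemma 4.1 we may assume that the generic fibre $X_\eta$ is $F_k$, respectively $X_s$ with $s\in S(k)$. For $F$ we apply that lemma with $S$ a point, and for $X_s$ we use Lemma 5.2.

At the generic point of $X_\eta$, trivialize $U$ and choose generators $x,y\in\mathfrak{sl}_2(\mathbb K)$ of the two tautological lines. Then
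$$x^2=aI,\qquad y^2=bI,\qquad xy+yx=0,$$
with $a=-\det x\ne0$ and $b=-\det y\ne0$.

The generators $x,y$ are rational sections of $\mathcal O(-h_1)$ and $\mathcal O(-h_2)$. Let $L_1,L_2$ be the negatives of their divisors. Then $L_i\sim h_i$, and $a\in H^0(2L_1)$, $b\in H^0(2L_2)$.

Take any nonzero $e\in\mathbb K^2$. The three vectors $xe,ye,e$ are linearly dependent, so
$$(\alpha x+\beta y)e=\gamma e$$
for some $(\alpha,\beta,\gamma)\ne0$. Since $(\alpha x+\beta y)^2=(a\alpha^2+b\beta^2)I$, we obtain
$$a\alpha^2+b\beta^2=\gamma^2 .$$
By Corollary 3.2, one of $h_1$, $h_2$, $h_1+h_2$ has a nonzero section on $X_\eta$. This contradicts Lemma 5.1 and proves Theorem A. ∎

## 6. Proof of Theorem B

Let $\omega$ be a primitive cube root of unity. Put $\mathfrak g=\mathfrak{sl}_3$, and let $\mathsf Q\subset\mathbb P(\mathfrak g)$ be the smooth six-dimensional quadric $\operatorname{tr}x^2=0$.

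### Step 1: the fibre

For $[x]\in\mathsf Q$, set
$$\mathcal S_x=\{y\in\mathfrak g:\ xy-\omega yx\text{ is a scalar matrix}\}.$$

The dense $PGL_3$-orbit of $\mathsf Q$ contains $x=\operatorname{diag}(1,\omega,\omega^2)$. There $\mathcal S_x$ has basis $E_{21},E_{32},E_{13},x^{-1}$, and it is isotropic for the trace form. The unique closed orbit contains $x=E_{13}$. There $\mathcal S_x$ consists of the traceless upper triangular matrices with $y_{33}=\omega y_{11}$, and again has dimension $4$.

By semicontinuity, $\mathcal S$ is a vector bundle of rank $4$ on $\mathsf Q$. By continuity, all its fibres are isotropic. Put
$$\Phi_\omega=\mathbb P(\mathcal S)\subset\mathsf Q\times\mathsf Q .$$
Exchanging $x$ and $y$ maps $\Phi_\omega$ to $\Phi_{\bar\omega}$, so both projections are $\mathbb P^3$-bundles. Restricting to their fibres shows that $-K_{\Phi_\omega}=4h_1+4h_2$, where $h_1,h_2$ are the hyperplane classes. Comparing with the projective bundle formula gives $\det\mathcal S^*=\mathcal O_{\mathsf Q}(2)$.

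Each family of maximal isotropic subspaces of $\mathfrak g$ is a six-dimensional quadric $\mathsf Q'$, on which the dual tautological bundle has determinant $\mathcal O(2)$. So the map $\mathsf Q\to\mathsf Q'$ given by $[x]\mapsto\mathcal S_x$ pulls $\mathcal O(1)$ back to $\mathcal O(1)$. It is therefore finite of degree one, hence an isomorphism. Consequently $\Phi_\omega$ is homogeneous under $SO_8$.

### Step 2: the Fano manifold

Let $B=\operatorname{Gr}(3,9)$ and $\mathcal V=\mathfrak{sl}(U)$. Let
$$F_\omega\subset\mathbb P(\mathcal V)\times_B\mathbb P(\mathcal V)$$
be the associated $\Phi_\omega$-bundle. By Lemma 4.2(3), $H^1(T_{F_\omega})=0$.

The classes $A_i=h_i+H$ are globally generated, because $\mathcal V^*(H)$ is a quotient of $U^*\otimes\Lambda^2U^*$. Since $PGL_3$ has no nontrivial characters, the formula for $K_{\Phi_\omega}$ also holds relatively over $B$. Thus $-K_{F_\omega}=H+4A_1+4A_2$.

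Define the $28$-fold
$$Z_\omega=\mathbb P_{F_\omega}\bigl(\mathcal O\oplus\mathcal O(-A_1)\bigr),$$
and let $\xi$ be the class of its $\mathcal O(1)$. Then
$$-K_{Z_\omega}=H+2\xi+3A_1+4A_2. \tag{4}$$
The classes $H,\xi,A_1,A_2$ are globally generated and together embed $Z_\omega$. So $Z_\omega$ is Fano.

It is also rigid. The relative tangent bundle over $F_\omega$ has direct image $\mathcal O\oplus\mathcal O(A_1)\oplus\mathcal O(-A_1)$ and no higher direct images. All three summands have $H^1=0$ by Kodaira vanishing.

The four classes in (4) form a basis of the Picard group. They also generate the nef cone, because the dual basis is represented by the following curves.

- For $\xi$, take a fibre of $Z_\omega\to F_\omega$. The other three curves lie in the section $\mathbb P(\mathcal O)\cong F_\omega$, where $\xi$ is trivial.
- For $A_1$ and $A_2$, take lines in the fibres of the two projections of $\Phi_\omega$.
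- For $H$, take a line in $B$. On it $U\cong\mathcal O^2\oplus\mathcal O(-1)$, so $\mathcal V$ has a subbundle $\mathcal O(1)$ of square-zero endomorphisms. Let both $[x]$ and $[y]$ be this subbundle. The resulting curve has $H$-degree $1$ and $A_i$-degree $0$.

### Step 3: the variety remembers $\omega$

Consider a product
$$W=Z_{\omega_1}\times\dots\times Z_{\omega_j}\times\mathbb P^{n-28j},\qquad\omega_i\in\{\omega,\bar\omega\}.$$
It is a rigid Fano manifold. We claim that its isomorphism class determines the multiset $\{\omega_i\}$.

An isomorphism between two such products matches the primitive generators of the nef cones and preserves their coefficients in $-K$. The generator from the projective space, if present, is the only one whose contraction has dimension one less than its coefficient. Indeed, all the others have coefficient at most $4$ and contraction of dimension at least $6$. By (4), the isomorphism therefore preserves the types $H,\xi,A_1,A_2$.

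A difference $A_i-H$ has an effective multiple exactly when its two terms come from the same factor. In that case $\det x$ or $\det y$ is a section of $3h_i$. Otherwise the class is negative on a covering family of curves. So the isomorphism matches the triples $(H,A_1,A_2)$ factor by factor. Passing to the contractions defined by $H+A_1+A_2$, we get isomorphisms
$$\varphi:F_{\zeta}\to F_{\zeta'},\qquad \zeta,\zeta'\in\{\omega,\bar\omega\},$$
that preserve $H,h_1,h_2$. It remains to show that $\zeta=\zeta'$.

The map $\varphi$ induces an automorphism of $B$. Since $\operatorname{Aut}B=PGL_9$ acts on $F_{\zeta'}$, we may assume that this automorphism is the identity. For each $i$, the map $\varphi$ then induces an automorphism of the direct image $\mathcal V^*$ of $\mathcal O(h_i)$. That automorphism is scalar, by Lemma 4.2(2) and the irreducibility of $\mathfrak g$.

Hence $\varphi$ commutes with both projections to $\mathbb P(\mathcal V)$. So $\Phi_\zeta=\Phi_{\zeta'}$ as subsets of $\mathsf Q\times\mathsf Q$. But $(\operatorname{diag}(1,\omega,\omega^2),E_{21})$ lies in $\Phi_\omega$ and not in $\Phi_{\bar\omega}$. Therefore $\zeta=\zeta'$.

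We obtain $j+1$ pairwise non-isomorphic rigid Fano manifolds $W$. By §4 they lie in distinct deformation families.

### Step 4: the quantum periods agree

The quantum period of a Fano manifold $X$ is
$$G_X(t)=1+\sum_{d\ge2}\ \sum_{-K_X\cdot\beta=d}\langle\tau_{d-2}\,\mathrm{pt}\rangle_{0,1,\beta}\;t^d .$$
Its coefficients are degrees of zero-cycles built from moduli stacks of stable maps, their virtual classes and their cotangent line classes. These algebraic constructions commute with base change by an automorphism of $\mathbb C$.

The variety $Z_{\bar\omega}$ is the base change of $Z_\omega$ by complex conjugation. Hence $G_{Z_\omega}=G_{Z_{\bar\omega}}$. Quantum periods are multiplicative under products [CCGK], so all the manifolds $W$ have the same quantum period. This proves Theorem B. ∎
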